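\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cl}{\mathfrak{c}}
\newcommand{\de}{d_{\mathrm{e}}}

\begin{document}

\title{The Brownian sphere as the scaling limit of weakly interacting planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reweight a regular critical Boltzmann planar map by an arbitrary bounded interaction of finite range, which may depend on the local geometry and on spins. We prove that for small coupling the map converges to the Brownian sphere in the Gromov--Hausdorff--Prokhorov sense. This holds for the graph distance, the dual graph distance, and first-passage percolation on the map or its dual, and all these distances are asymptotically proportional. At zero coupling we obtain the scaling limit of the duals of all regular critical Boltzmann maps, including uniform $p$-regular planar maps for every $p\geq3$. The proof combines a cluster expansion with a time reversal of the lazy peeling process.
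\end{abstract}
\maketitle

\section{Introduction}

The Brownian sphere is believed to play the role for random surfaces that Brownian motion plays for random paths. Le Gall \cite{LG} and Miermont \cite{Mie13} proved that it is the scaling limit of uniform quadrangulations. Their result has been extended to all regular critical Boltzmann maps \cite{LG,Mar,ABA}, and to several classes defined by connectivity or colouring constraints (see \cite{Car,Stu} and the references there). The prediction from physics goes much further: short-range modifications of the model, and matter away from its critical point, should not change the limit. The available proofs start from a bijection with trees or from an exact decomposition, and a generic perturbation destroys both.

One way to perturb the model is to change the distance. Curien and Le Gall \cite{CLG} showed that on uniform triangulations the dual distance and first-passage distances are asymptotically proportional to the graph distance. Leh\'ericy \cite{Leh} treated first-passage percolation on uniform quadrangulations and uniform maps. For general face weights, the comparison of these distances was among the motivations of Budd's lazy peeling process \cite{Bud}. That dual and primal distances behave alike is stated as a conjecture in \cite[Section 1.1]{Kam}.

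Another way is to change the measure, for instance by weighting vertices as well as faces, or by coupling the map to a spin system. For Ising triangulations, which are exactly solvable, the local limit is known at all temperatures \cite{AMS}. For critical Fortuin--Kasteleyn maps, convergence to Liouville quantum gravity spheres has recently been announced \cite{OAI}. We know of no earlier scaling limit for a general interaction.

Here we treat both kinds of perturbation. We multiply the Boltzmann weight of a map by $\exp(\beta\sum_eF(e))$, where $F(e)$ is any bounded function of a neighbourhood of the edge $e$ and of the spins in it. We prove that for small $|\beta|$ the scaling limit is the Brownian sphere, jointly for primal, dual and first-passage distances. No solvability is assumed. The case $\beta=0$ establishes the conjectured comparison of distances on the sphere for all regular critical weights, bipartite or not.

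The proof has two parts. First we compare distances on Boltzmann maps whose faces carry independent random metrics. The strategy of subadditivity in a half-plane, made uniform by the coalescence of geodesics, is that of \cite{CLG}. In place of the explicit decomposition of triangulations used there we take the Eden model, which is a peeling process \cite{AB,BC}, and run it backwards in time. The reversal of this exploration was introduced by Kammerer \cite{Kam}, conditionally on the perimeter process. Without that conditioning it is comparable to a particle system with constant rates, for every weight sequence. Second, a cluster expansion presents the interacting map as a tree of Boltzmann maps with effective face weights, in the spirit of the gasket decomposition \cite{BBG} and of stuffed maps \cite{Bor}. We show that the effective weights are regular critical and that one map in the tree carries the whole large-scale geometry, as happens for cores of quadrangulations \cite{AW}.

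Some smallness condition should be necessary, since the critical Ising model is an interaction of this kind and has different exponents \cite{AMS}. We do not compute the scaling constants. Hard constraints, and face weights without exponential tails, are not covered.

Section \ref{sec:model} defines the model and states the main theorem. Section \ref{sec:dec} introduces decorated Boltzmann maps, Section \ref{sec:rev} reverses their peeling process, and Section \ref{sec:dist} compares their distances. The cluster expansion is set up in Section \ref{sec:cluster} and applied in Section \ref{sec:main}. Section \ref{sec:ex} gives examples. The arguments that rest on the Bouttier--Di~Francesco--Guitter bijection are collected in Appendix \ref{sec:app}.

\section{Planar maps with local interactions}\label{sec:model}

We view a planar map $\m$ as a collection of polygons whose \emph{sides} are glued in pairs to form a sphere. A side is oriented with its face on the left, so it has a tail and a head. The root is a distinguished side. Given non-negative weights $\q=(q_1,q_2,\ldots)$, with $q_k>0$ for some $k\geq3$, set $w_\q(\m)=\prod_fq_{\deg f}$. We always take $\q$ regular critical, a notion recalled in Section \ref{sec:dec}. This covers uniform $p$-angulations for all $p\geq3$, and uniform maps.

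Call two vertices \emph{close} if they lie on a common face. For a side $e$ and an integer $R\geq0$, let $U_R(e)$ be the set of vertices reached from the tail of $e$ in at most $R$ steps between close vertices. The \emph{neighbourhood} $B_R(e)$ consists of the faces incident to $U_R(e)$, glued along the edges incident to $U_R(e)$, and rooted at $e$.

Put a spin, with values in an arbitrary probability space, on each vertex, edge and face, and let $\pi$ be the product measure. The neighbourhood $B_R(e)$ inherits the spins of its faces, of its glued edges and of $U_R(e)$. An \emph{interaction of range $R$} is a measurable function $F$ of such a neighbourhood with spins, with $|F|\leq1$. Let $M_n$ be the random rooted map with $n$ edges whose law is proportional to
\begin{equation}\label{eq:model}
w_\q(\m)\int\exp\Big(\beta\sum_{e}F(B_R(e))\Big)\,\mathrm d\pi,
\end{equation}
the sum being over all sides. Here $n$ runs over the multiples of the greatest common divisor of the edge numbers of maps with positive weight and at least two vertices.

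Give the edges independent lengths, with a common law on $(0,\infty)$ that has an exponential moment. Constant lengths are allowed. The \emph{primal passage distance} between two sides is the length of a shortest path between their heads. The \emph{dual passage distance} is the length of a shortest dual path between their faces. Points at distance zero are identified.

\begin{theorem}\label{thm:main}
Let $\q$ be regular critical and $R\geq0$. There is $\beta_0=\beta_0(\q,R)>0$ such that the following holds for $|\beta|\leq\beta_0$ and every interaction of range $R$. For each primal or dual passage distance $\delta$ there is $c_\delta\in(0,\infty)$ such that the set of sides of $M_n$, with the distance $\delta/(c_\delta n^{1/4})$ and the uniform probability measure, converges in distribution to the Brownian sphere for the Gromov--Hausdorff--Prokhorov (GHP) topology. For any two passage distances,
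\[
n^{-1/4}\max_{e,e'}\left|\frac{\delta(e,e')}{c_\delta}-\frac{\delta'(e,e')}{c_{\delta'}}\right|\longrightarrow0\qquad\text{in probability.}
\]
\end{theorem}

\section{Decorated Boltzmann planar maps}\label{sec:dec}

We first recall some results of \cite{Bud}. Let $W^{(l)}$ and $W^{(l)}_\bullet$ be the total weights of unpointed and pointed maps with root face of degree $l$, the root face carrying no weight. The sequence $\q$ is \emph{admissible} if these are finite. Let $c_+$ be the exponential growth rate of $W_\bullet^{(l)}$, and set
\[
h(l)=c_+^{-l}W_\bullet^{(l)},\qquad \nu(k)=q_{k+2}c_+^k\quad(k\geq-1),\qquad\nu(k)=2W^{(-k-2)}c_+^k\quad(k\leq-2).
\]
Then $\nu$ is the step law of a random walk, and $h(l)$ is the probability that $l$ is one of its strict descending ladder heights. The sequence is \emph{critical} if the walk oscillates, and \emph{regular critical} if in addition the positive tail of $\nu$ decays exponentially. In that case
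\begin{equation}\label{eq:facts}
\sum_kk\nu(k)=0,\qquad W^{(l)}\asymp c_+^l(l+1)^{-5/2},\qquad h(l)\asymp(l+1)^{-1/2}.
\end{equation}
If $\q$ is bipartite, all degrees and perimeters are understood to be even. Constants $c,C>0$ may change from line to line.

A \emph{Boltzmann map} is a rooted map with law proportional to $w_\q$. Opening its root edge gives it a root face of degree two. Write $\Pp_\bullet^{(l)}$ for the pointed law with root face of degree $l$. Write $\Pp$ for the law of the pointed Boltzmann map whose root points away from the marked vertex $v$, and $\rho$ for the head of the root. Let $V$ and $E$ be the numbers of vertices and edges, and $d$ the graph distance. Along the possible values of $V$ we have (see Section \ref{sec:mobiles})
\begin{equation}\label{eq:vol}
\Pp(V=m)\sim cm^{-3/2},\qquad \Pp_\bullet^{(l)}(V\geq m)\leq Cl\,m^{-1/2}.
\end{equation}
Under $\Pp(\,\cdot\mid V=m)$ the vertex set, with the distance $m^{-1/4}d$ and the uniform measure, converges for the GHP topology to a multiple of the Brownian sphere \cite{LG,Mar,ABA}. The limit is homeomorphic to the sphere \cite{LGP}, and its measure has full support.

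\subsection{Decorations}
Each side has two \emph{ports}, one at its tail and one at its head. A \emph{decoration} of a face $f$ is a pseudo-metric on its $2\deg f$ ports, with diameter $\Delta_f$. We decorate the faces independently, with a rotation-invariant law for each degree $k$ and expectation $\E_k$. Any two ports of a face are joined by a \emph{link} whose length is their distance. When two sides are glued, the tail port of each is linked to the head port of the other, with length zero. Let $\delta$ be the resulting path distance. We regard $d$ also as a distance between ports. We make two assumptions.
\begin{itemize}
\item[(D1)] $\sum_k\nu(k-2)\,\E_k[e^{\theta(k+\Delta)}]<\infty$ for some $\theta>0$.
\item[(D2)] Each decoration determines a number $\omega_f>0$ such that one of the following holds for all faces. Either ports at different corners of $f$ are at distance at least $\omega_f$ (primal type), or each tail port of $f$ is at distance at least $\omega_f$ from all other ports of $f$ (dual type).
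\end{itemize}

Passage distances fit this scheme, even after each face has been replaced by a \emph{patch}, that is, a disk glued from polygons. Any edge length is distributed as the minimum of two i.i.d.\ variables, which again have an exponential moment. We attach one of them to each side of the edge. In the primal case the decoration is the distance within the patch, a boundary side having its own length. In the dual case we take the weighted dual graph of the patch. We place the head port of each boundary side at its face, and join the tail port to that face by the length of the side. In both cases $\delta$, evaluated at head ports, is the passage distance of the assembled map.

Let $\Q_n=\Pp(\,\cdot\mid n\leq V\leq2n)$. By \eqref{eq:vol}, $\Q_n\leq C\sqrt n\,\Pp^{(2)}_\bullet$.

\begin{theorem}\label{thm:dec}
Under \textup{(D1)} and \textup{(D2)} there is $\kappa\in(0,\infty)$ such that $n^{-1/4}\max|\delta-\kappa d|\to0$ in probability under $\Q_n$.
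\end{theorem}

This is proved in Section \ref{sec:dist}. We will need it under a finer conditioning. Suppose each decoration comes with an integer \emph{size} $s_f\geq\deg f$, and let $N=\sum_fs_f$. Let $E^+$ be the number of edges whose ends are at different distances from $v$.

\begin{proposition}\label{prop:size}
Assume also that $\sum_k\nu(k-2)e^{\theta k}\E_k[s^{5/4}]<\infty$ for some $\theta>0$, and that $\Pp(N=n)\sim cn^{-3/2}$ along the multiples of the greatest common divisor of the values of $N$. Then the following hold under $\Pp(\,\cdot\mid N=n)$.
\begin{itemize}
\item[(a)] $V/n$ and $E^+/n$ converge in probability to positive constants, and $\max_fs_f\leq n^{4/5}$ with probability tending to one.
\item[(b)] $n^{-1/4}\max|\delta-\kappa d|\to0$ in probability.
\item[(c)] The map, with the distance $n^{-1/4}d$ and a mass $s_f/n$ at one vertex of each face $f$, converges for the GHP topology to a multiple of the Brownian sphere.
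\end{itemize}
\end{proposition}

We deduce this from Theorem \ref{thm:dec} in Section \ref{sec:proofsize}.

\subsection{A priori bounds}
Call a set $B$ of vertices \emph{connected} if it is connected by steps between close vertices. Let $\|B\|$ be the sum of $\deg f+\Delta_f$ over the faces incident to $B$.

\begin{lemma}\label{lem:animal}
There is $K$ such that, for all $m\geq1$, the following has probability at most $e^{-m}$ in a decorated Boltzmann map: some connected set $B$ containing the tail of the root has $|B|\leq m$ and $\|B\|>Km$.
\end{lemma}
\begin{proof}
Peel the map without filling in holes. By \eqref{eq:facts}, a step in a hole of degree $l$ reveals a face of degree $k$ with probability $q_kW^{(l+k-2)}/W^{(l)}\leq C\nu(k-2)$. If $l\geq2$, a step next to a given vertex closes up that vertex with probability $W^{(l-2)}/W^{(l)}\geq c$. If $l=1$, the degree changes with probability $1-q_2>0$. So the number of steps needed to close up a given vertex has a uniform exponential tail. By (D1), the sum $Y$ of $\deg f+\Delta_f$ over the faces revealed meanwhile satisfies $\E[e^{\theta Y}\mid\text{past}]\leq2$ for some $\theta>0$.

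Number the corners in order of discovery. A finite set $I$ of integers defines a peeling algorithm: close up the vertices at the corners numbered by $I$, in increasing order, and stop if a number has not yet been assigned. If $B$ is as in the statement and $D=\lceil\|B\|\rceil$, then some $I\subset\{1,\ldots,2D\}$ with $|I|\leq m$ reveals exactly the faces incident to $B$. To find it, always choose the first corner at an untreated vertex of $B$. The probability is therefore at most $C\sum_{D>Km}(2eD/m)^m2^me^{-\theta D}$, which is below $e^{-m}$ for large $K$.
\end{proof}

From now on $\Lambda=\lceil\log^2n\rceil$.

\begin{lemma}\label{lem:apriori}
Outside an event whose probability decays faster than any power of $n$, a decorated Boltzmann map with $V\leq n$ satisfies
\begin{gather*}
E\leq C(V+\Lambda),\qquad\max_f(\deg f+\Delta_f)\leq C\Lambda,\qquad\delta\leq C(d+\Lambda),\\
d\leq C(\delta+\Lambda),\qquad\max d\leq n^{0.26}.
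\end{gather*}
\end{lemma}
\begin{proof}
Lemma \ref{lem:animal} gives $E\leq Kn$. By invariance under rerooting and a union bound it then gives $\|B\|\leq K(|B|+\Lambda)$ for all connected $B$. The first three bounds follow, the third by taking for $B$ a geodesic.

For the fourth, consider the incidence graph on the vertices, edges and faces. A self-avoiding path with $j\geq\Lambda$ nodes in this graph has total degree at most $Cj$, as one sees by choosing a vertex at each node that is not a face. By the inequality of arithmetic and geometric means, simple random walk follows it with probability at least $C^{-j}$. Hence at most $C^j$ such paths start at each node.

Consider those paths in which every other node is a face. Nine tenths of their faces have degree below a constant. Given the map, the $\omega_f$ are independent. So for small $a>0$ a union bound shows that on every such path at most a fifth of the faces have $\omega_f<a$.

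After erasing loops, a $\delta$-geodesic yields a path of this kind, alternating with vertices in the primal type and with edges in the dual type. If it has $j$ nodes then $d\leq C(j+\Lambda)$. If $f_1,f_2,\ldots$ are its faces, (D2) bounds the length of the geodesic below by $\frac12\sum_i\min(\omega_{f_i},\omega_{f_{i+1}})$, with the two extreme terms omitted. This is at least $caj$ when $j\geq\Lambda$. The fifth bound is proved in Section \ref{sec:mobiles}.
\end{proof}

\section{The reversed peeling process}\label{sec:rev}

\subsection{The Eden model and its reversal}
Run the lazy peeling process of \cite{Bud} from the opened root edge towards $v$, peeling each side of the frontier at rate one. The root digon carries links of length zero that restore the gluing. Let $F_t$ be the frontier, that is, the cycle of sides not yet glued. Let $l_t$ be its length and $\zeta$ the time at which it vanishes. From length $l$, each of the following moves occurs at rate $\nu(k)h(l+k)/h(l)$ in each of $l$ positions.
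\begin{itemize}
\item For $k\geq0$, a new face of degree $k+2$ is glued to a side, which is thereby replaced by $k+1$ sides.
\item For $k<0$, a block of $|k|$ consecutive sides is removed. If $k=-1$, the side is glued to a face of degree one. Otherwise the two end sides are glued together, and the hole between them is filled with an independent decorated Boltzmann map.
\end{itemize}
This process follows the growth of the ball around the root for the dual passage distance $\de$ with exponential lengths of mean one \cite{AB,BC}. We take these lengths independent of the decorations. By Lemma \ref{lem:apriori}, with high probability under $\Q_n$ the distances $d$, $\delta$ and $\de$ are comparable up to constant factors and errors $O(\Lambda)$. Moreover, for $s\leq t<\zeta$ and every port $x$ of $F_t$,
\begin{equation}\label{eq:eden}
\de(\rho,x)=t+O(\Lambda),\qquad\de(x,F_s)\leq t-s+O(\Lambda),\qquad\de(\rho,v)=\zeta+O(\Lambda).
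\end{equation}

The \emph{annulus} $A_{s,t}$ consists of the links created during $(s,t]$, with top $F_t$ and bottom $F_s$. We mark a uniform side of its top.

The \emph{reversed process} starts, under $\hat\Pp_b$, from a cycle of $b$ sides with one side marked, and builds an annulus from the top down. Call the junction of two consecutive sides a \emph{gap}.
\begin{itemize}
\item For $k\geq0$, each block of $k+1$ consecutive sides \emph{merges} at rate $\nu(k)$. Its sides become sides of a new decorated face of degree $k+2$. The last side of this face is glued to a new side, which replaces the block.
\item For $k<0$, a block of $|k|$ sides, glued and filled as above, is \emph{inserted} in each gap at rate $\nu(k)$.
\end{itemize}
From length $l$, mergers with $k\geq l$ kill the process, at rate $l\nu(k)$.

\begin{lemma}\label{lem:rev}
Let $\mathcal E$ be a set of annuli, $T\geq0$ and $\epsilon\in(0,1]$. Under $\Q_n$ we have $\E\zeta\leq Cn^{1/4}$ and
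\[
\E\,\mathrm{Leb}\{t\in[T,\zeta):A_{t-T,t}\in\mathcal E\}\leq Cn^{1/4}\Big(\sqrt\epsilon+\frac1{\sqrt\epsilon}\max_{\epsilon\sqrt n\leq b\leq\sqrt n/\epsilon}\hat\Pp_b(\mathcal E)\Big),
\]
where the reversed process is run for time $T$.
\end{lemma}
\begin{proof}
Let $G(b,a)$ be the Green function of the $\nu$-walk killed outside the positive integers. Decompose a path at the first visit to its minimum. The renewal masses of the weak ascending ladder heights are bounded, so
\[
G(b,a)\leq C\sum_{j=1}^{a\wedge b}h(b-j)\leq C\,\frac{a\wedge b}{\sqrt b}.
\]
Under $\Pp_\bullet^{(b)}$ the expected time spent at perimeter $a$ is $G(b,a)h(a)/(ah(b))$. Summing over $a$ gives $\E^{(b)}_\bullet\zeta\leq C\sqrt b$.

Both processes leave length $l$ at total rate $l$. Take a history of duration $T$ with steps $k_i$, from a bottom of length $a$ to a top of length $b$, with a marked side on each. Put $w=\prod_i\nu(k_i)\exp(-\int l_t\,\mathrm dt)$. With the final mark chosen uniformly, this history has density $wh(b)/(bh(a))$ forwards and $w/a$ backwards. Multiplying by the expected time spent at $a$ gives
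\begin{equation}\label{eq:rev}
\int_T^\infty\Pp^{(2)}_\bullet(l_t=b,\ A_{t-T,t}\in\mathcal E)\,\mathrm dt=\frac{h(b)}{b\,h(2)}\sum_{a\geq1}G(2,a)\,\hat\Pp_b(\mathcal E,\ l_T=a)\leq Cb^{-3/2}\,\hat\Pp_b(\mathcal E).
\end{equation}
Since $\Q_n\leq C\sqrt n\,\Pp_\bullet^{(2)}$, this handles all times with $l_t\geq\epsilon\sqrt n$.

Now consider times with $l_t<\epsilon\sqrt n$. By \eqref{eq:vol} and \eqref{eq:rev}, those at which the unexplored map has at least $n/2$ vertices contribute at most $C\sum_{b<\epsilon\sqrt n}b^{-1/2}$. The others come after the first time at which the perimeter is below $\epsilon\sqrt n$ and $n/2$ vertices have been explored. This stopping time is finite with $\Pp_\bullet^{(2)}$-probability at most $Cn^{-1/2}$, and the expected remaining lifetime is then at most $C(\epsilon\sqrt n)^{1/2}$. Both contributions are $O(\sqrt\epsilon\,n^{1/4})$. The bound on $\E\zeta$ is the case $T=0$, $\epsilon=1/2$.
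\end{proof}

\subsection{The half-plane process}
The reversed rates also make sense on a bi-infinite line of sides. A \emph{window} is a finite interval of sides, and its \emph{width} is its number of inner gaps. It is affected by insertions in these gaps and by mergers of blocks that meet it. Thus it evolves as a Markov process on its own, in which the sides of a new face that stick out of the window are left free. The links it creates up to time $T$ form its \emph{sector}. These processes are consistent under inclusion of windows, and their projective limit is the \emph{half-plane process}. The line of sides at time $t$ is called \emph{level} $t$.

The side that replaces a merged block is the \emph{ancestor} of the sides in the block, and a side is its own ancestor until it merges. The \emph{lineage} of a side consists of its successive ancestors and the faces between them. A path cannot cross a lineage without visiting one of its ports. The \emph{cost} of a lineage is the sum of $\Delta_f$ over its faces. It bounds the distance between any two ports of the lineage as soon as there is at least one face. Faces of degree $k+2$ appear on a lineage at rate $(k+1)\nu(k)$. So by (D1) there is $C_0$ such that, over a time interval of length $t$,
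\begin{equation}\label{eq:cost}
\Pp(\text{a given lineage has no face, or has cost more than }C_0t)\leq Ce^{-ct}.
\end{equation}

\begin{lemma}\label{lem:window}
Let $Z_t$ be the width at time $t$ of a window of initial width $m$.
\begin{itemize}
\item[(a)] $\E Z_t\leq m$, and $Z$ leaves $(m/2,2m)$ before time $T$ with probability at most $CT/\sqrt m$.
\item[(b)] The sides of the window have on average at most $1+Cm/T^2$ distinct ancestors at level $T$.
\item[(c)] The sectors of two windows separated by $m$ gaps are independent up to an error $CT/\sqrt m$ in total variation. Under $\hat\Pp_b$, the sector of a window of width between $b/5$ and $4b/5$ has its half-plane law up to an error $CT/\sqrt b$.
\end{itemize}
\end{lemma}
\begin{proof}
Each gap lies inside exactly $k$ blocks of $k+1$ sides, so $Z$ has drift $-Z\sum_kk\nu(k)=0$. In particular it does not explode, and $\E Z_t\leq m$. Let $\varphi\geq0$ be smooth, with $\varphi(1)=0$ and $\varphi=1$ outside $(1/2,2)$. While $Z\leq2m$, the drift of $\varphi(Z/m)$ is at most $Cm\sum_k\nu(k)\min(|k|/m,k^2/m^2)\leq C/\sqrt m$. This gives (a), which also shows that all levels are bi-infinite.

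For (b), take $m=1$. For $0<\alpha\leq1$, convexity and \eqref{eq:facts} show that the drift of $e^{-\alpha Z}$ is at least
\[
Ze^{-\alpha Z}\sum_{j\geq1}\nu(-j)(e^{-\alpha j}-1+\alpha j)\geq c\alpha^{3/2}Ze^{-\alpha Z}.
\]
With $\alpha(t)=(1+c(T-t)/2)^{-2}$, which solves $\alpha'=c\alpha^{3/2}$, the process $e^{-\alpha(t)Z_t}$ is therefore a submartingale. Hence $(1-e^{-1})\Pp(Z_T>0)\leq\alpha(0)\leq C/T^2$. Summing over pairs of adjacent sides gives (b).

In (c), the rates differ only for blocks that span all the separating gaps or, on the cycle, the whole window or its complement. As long as the widths of these intervals stay within a factor two of their initial values, such blocks have exponentially small total rate. Now apply (a).
\end{proof}

\section{Scaling limit of the distances}\label{sec:dist}

In the half-plane, let $X_T$ be the distance from the head port of a given side at level $0$ to level $T$.

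\begin{lemma}\label{lem:sub}
There is $\lambda\in[0,\infty)$ with $X_T/T\to\lambda$ in $L^1$. The same holds for the tail port.
\end{lemma}
\begin{proof}
The distances from the two ports differ by at most the diameter $\Delta$ of the first face on the lineage. Both are bounded by the cost of the lineage. Set $\lambda=\inf_T(\E X_T+\E\Delta+1)/T$, so that $\liminf\E X_T/T\geq\lambda$. Follow a path to level $T$ that is optimal up to an error of one, and start afresh from its endpoint. By the Markov property, $X_{jT}$ is bounded by a sum of $j$ i.i.d.\ variables of mean at most $\E X_T+\E\Delta+1$. As $X_t$ is non-decreasing, $\E(X_t/t-\lambda)^+\to0$. The two bounds give the claim.
\end{proof}

\begin{lemma}\label{lem:unif}
Fix $A,\epsilon>0$ and a window of width $\lceil AT^2\rceil$. With probability tending to one as $T\to\infty$, every port of the window is within distance $(\lambda+\epsilon)T$ of level $T$, and every path in the sector from level $0$ to level $T$ has length at least $(\lambda-\epsilon)T$.
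\end{lemma}
\begin{proof}
Fix a small $\theta>0$ and a large integer $J$, and put $s_j=j\theta T/J$ for $0\leq j\leq J$. Let $I_j$ be the window at time $s_j$, and $U_j\subset I_j$ the set of ancestors of $I_{j-1}$. By Lemma \ref{lem:window}, $\E|U_j|$ stays bounded as $T\to\infty$. By the Markov property and Lemma \ref{lem:sub}, with high probability every port of every $U_j$ is at distance $\lambda(T-s_j)+o(T)$ from level $T$, using only links created after $s_j$. By \eqref{eq:cost} we may also assume that all lineages from all $I_j$ cost at most $2C_0\theta T$ up to time $2\theta T$. Following a lineage from $I_0$ to $U_1$ gives the upper bound.

Let $K_j$ be the number of ancestors of $I_j$ at level $2\theta T$. It is non-decreasing in $j$, and $\E K_J\leq1+CA/\theta^2$ whatever $J$ is. With probability at least $1-\E K_J/J$ we have $K_J\leq J$, and then $K_{j-1}=K_j$ for some $j$. For this $j$, every side of $I_j$ shares its ancestor at level $2\theta T$ with a side of $U_j$. So every port of $I_j$ is within distance $4C_0\theta T$ of a port of $U_j$, using links created after $s_j$.

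A path across the sector ends with a path from $I_j$ to level $T$ made of such links. Its length is therefore at least $\lambda(1-\theta)T-4C_0\theta T-o(T)$. Choose $\theta$ small and let $J\to\infty$.
\end{proof}

To pass from the half-plane to an annulus we must exclude short paths that travel far sideways. A \emph{lateral crossing} of a sector is a path within it that joins the lineages of the two end sides of the window.

\begin{lemma}\label{lem:lateral}
Fix $M>0$. Let $p(m,T)$ be the probability that the sector of a window of width $\lceil m\rceil$ has a lateral crossing of length at most $MT$. Then $\lim_{A\to\infty}\limsup_{T\to\infty}p(AT^2,T)=0$.
\end{lemma}
\begin{proof}
A lateral crossing contains one for each subwindow. So $p(m,T)$ is non-increasing in $m$, and the limit $p$ exists. Lemma \ref{lem:window}(c) gives $p(4m,T)\leq p(m,T)^2+CT/\sqrt m$ for large $m$. Hence $p\leq p^2$, and it suffices to rule out $p=1$.

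Suppose $p=1$. Fix a small $\eta>0$, and put $\epsilon=\sqrt\eta$ and $A=1/(\epsilon\eta^2)$. Take $T\to\infty$ along a sequence with $p(AT^2,T)\to1$, and let $n=\lceil(T/\eta)^4\rceil$. For $\epsilon\sqrt n\leq b\leq\sqrt n/\epsilon$, split the cycle into four nearly equal windows that share their end sides. By Lemma \ref{lem:window}(c) and \eqref{eq:cost}, with $\hat\Pp_b$-probability at least $1-C\eta/\sqrt\epsilon-o(1)$ all four sectors have lateral crossings of length at most $MT$, and all lineages from the top have a face and cost at most $C_0T$. Each of these lineages meets the crossing of its sector. So the top has diameter at most $4(M+2C_0)T$.

By Lemma \ref{lem:rev}, under $\Q_n$ the times at which $F_t$ has a larger $\delta$-diameter have expected measure at most $C(\eta^{1/4}+o(1))n^{1/4}$. On the other hand, $\zeta/n^{1/4}$ is bounded away from zero in probability, because $d(\rho,v)/n^{1/4}$ is. By \eqref{eq:eden} there is thus $a>0$, independent of $\eta$, such that the following has probability at least $1/2$ for small $\eta$ and large $n$ in our sequence. Some frontier has $d$-diameter at most $C\eta n^{1/4}$ and is at $d$-distance at least $an^{1/4}$ from both $\rho$ and $v$.

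Every path from $\rho$ to $v$ meets this frontier. Let $\eta\to0$ along a diagonal sequence, and use Skorokhod's representation. With positive probability, the frontiers converge along a subsequence to a point $z$ of the Brownian sphere, and $\rho$ and $v$ converge to points different from $z$. These two points are joined by a path avoiding $z$, since the limit is a topological sphere. Approximating this path by discrete paths gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dec}]
Fix $\epsilon_0\in(0,1)$. Call an annulus of duration $T$ \emph{good} if, within the annulus, every port of the top is at distance between $(\lambda-\epsilon_0)T$ and $(\lambda+\epsilon_0)T$ from the bottom.

Let $AT^2\leq b\leq A'T^2$, and split the top into four windows as above. Couple the sector of any three consecutive windows with the half-plane, by Lemma \ref{lem:window}(c). Suppose that neither outer window has a lateral crossing of length at most $(\lambda+1)T$. Then paths of that length from the middle window stay in the coupled sector, both in the annulus and in the half-plane. Lemmas \ref{lem:unif} and \ref{lem:lateral} therefore show that
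\[
\limsup_{T\to\infty}\ \max_{AT^2\leq b\leq A'T^2}\hat\Pp_b(\text{not good})
\]
tends to zero as $A\to\infty$, uniformly in $A'$.

Take $T=\eta n^{1/4}$, and let $L$ be the measure of the set of $t\in[T,\zeta)$ for which $A_{t-T,t}$ is not good. By Lemma \ref{lem:rev}, $n^{-1/4}\E L\to0$ as $n\to\infty$ and then $\eta\to0$. Some grid of mesh $T$ contains at most $L/T$ of these times. A path from $v$ to $\rho$ crosses the annuli of this grid along disjoint subpaths. Conversely, we can build a path by crossing them one after another. By \eqref{eq:eden}, each bad annulus and each of the two ends costs at most $CT$. So with high probability
\[
|\delta(\rho,v)-\lambda\zeta|\leq\epsilon_0\zeta+C(L+T).
\]
It follows that $\delta(\rho,v)=\lambda\zeta+o(n^{1/4})$ in probability, and $\lambda>0$ because $\delta$ and $\de$ are comparable. The same applies to $d$, with a constant $\lambda_d$. With $\kappa=\lambda/\lambda_d$ we get $\delta(\rho,v)-\kappa d(\rho,v)=o(n^{1/4})$.

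Given the unrooted map, each ordered pair of distinct vertices equals $(\rho,v)$ with probability at least $1/(2VE)$. Since $E\leq CV$ with high probability, the estimate holds for all but a vanishing fraction of pairs. By the GHP convergence and full support, for each $a>0$ the smallest mass of a $d$-ball of radius $an^{1/4}$ is bounded away from zero in probability. So every pair is within distance $an^{1/4}$ of a pair satisfying the estimate. The bound $\delta\leq C(d+\Lambda)$ completes the proof.
\end{proof}

\section{The cluster expansion}\label{sec:cluster}

We return to the model \eqref{eq:model}. We may assume $\beta\geq0$. Since the number of sides is fixed, we may replace $F$ by $F+1$. Write $e^{\beta(F(B_R(e))+1)}=1+\phi_e$, so that $0\leq\phi_e\leq\varepsilon:=e^{2\beta}-1$. Expanding the product shows that $M_n$ is the map underlying a random \emph{configuration} $(\m,X)$. Here $X$ is a set of \emph{active} sides, and the weight is
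\[
w_\q(\m)\int\prod_{e\in X}\phi_e\,\mathrm d\pi\geq0.
\]

Call an edge \emph{open} if it is incident to $U_R(e)$ for some $e\in X$. Gluing the faces along the open edges only produces connected surfaces, called \emph{clusters}. Their boundary components are called \emph{holes}. A cluster without active sides is a single face. Each $B_R(e)$ with $e\in X$ lies in one cluster and does not depend on how the holes are glued. Distinct clusters involve disjoint sets of spins. The weight of a configuration is therefore a product of weights $w(\cl)$, each depending only on a cluster $\cl$ and its active sides. Any gluing of clusters into a sphere is a configuration with those clusters. Let $|\cl|$ be the number of sides of $\cl$.

\begin{lemma}\label{lem:small}
There are $\gamma,C>0$, depending only on $\q$ and $R$, such that for small $\varepsilon$
\[
\sum_{\cl}w(\cl)\,e^{\gamma|\cl|}\prod_{H\text{ hole of }\cl}W^{(\deg H)}(\q)\leq C\varepsilon,
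\]
where the sum is over clusters with at least one active side, rooted at any side.
\end{lemma}
\begin{proof}
At the cost of a factor $|\cl|$ we may root at an active side. The product of the face weights and the disk functions is, up to a constant, the probability that the surface $\cl$ occurs at the root of a Boltzmann map. The sum is thus at most $C\,\E\sum_X\varepsilon^{|X|}e^{2\gamma|\cl(X)|}$. Here $X$ ranges over the sets of sides that contain the root and whose neighbourhoods form a single cluster $\cl(X)$.

Apply Lemma \ref{lem:animal} with $\Delta_f=0$. It gives a random $m_*$ with $\E e^{m_*/2}<\infty$ such that $\|B\|\leq K(|B|+m_*)$ for all connected $B$ containing the tail of the root. If two neighbourhoods share a face, the tails of their roots are at most $2R+1$ steps apart. So if $|X|=j$, the tails of $X$ lie in a connected set of at most $(2R+1)j$ vertices. Iterating the bound on $\|B\|$, the faces within $2R+1$ steps of this set have at most $D=K'(j+m_*)$ sides in total, for an integer $K'=K'(\q,R)$. In particular $|\cl(X)|\leq D$.

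We can discover $X$ by successively listing the sides within $2R+1$ steps of the elements already found. It is determined by its positions in this list, so there are at most $\binom Dj\leq\gamma^{-j}e^{\gamma D}$ such sets. With $3\gamma K'=1/2$, the sum is at most $C\sum_{j\geq1}(\varepsilon e^{1/2}/\gamma)^j\,\E e^{m_*/2}$.
\end{proof}

Draw a simple closed curve along each hole, just inside its cluster. These curves are disjoint, so the regions into which they cut the sphere form a tree. The regions are alternately clusters and neighbourhoods of connected sets of non-open edges. Capping a region of the second kind with disks gives an ordinary planar map, which we call a \emph{core}. Its faces correspond to holes. Behind each face of a core lies a patch, made of one cluster and everything in its other holes. A configuration with a distinguished core is the same thing as a planar map with an arbitrary such patch in each face.

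Let the size of a patch be its number of sides, and give each side an extra weight $g$. Let $p_k(g)$ be the total weight of patches of perimeter $k$ rooted on the boundary. With $\q_g=(g^kq_k)_k$, the description of a patch gives the identity of power series
\begin{equation}\label{eq:fixed}
\p(g)=\q_g+\Psi\big(g,(W^{(l)}(\p(g)))_{l\geq1}\big),\qquad\Psi_k(g,\mathbf w)=\sum_{\cl}w(\cl)g^{|\cl|}\prod_{H\neq H_0}w_{\deg H}.
\end{equation}
The sum is over clusters with an active side that are rooted on a hole $H_0$ of degree $k$.

Fix $\varrho\in(c_+,c_+e^{\gamma/4})$ smaller than the radius of convergence of $\sum_kq_kz^k$. By \eqref{eq:facts},
\begin{equation}\label{eq:rho}
\varrho^l\leq Ce^{\gamma l/3}W^{(l)}(\q).
\end{equation}
Let $W^{(k,l)}$ be the total weight of \emph{cylinders}, that is, maps with two distinguished rooted faces of degrees $k$ and $l$ that carry no weight. The next result is proved in Section \ref{sec:proofeff}.

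\begin{proposition}\label{prop:eff}
If $\varepsilon$ is small enough, depending only on $\q$ and $R$, there is $g_c\in(0,1]$ with the following properties.
\begin{itemize}
\item[(a)] $\p=\p(g_c)$ is regular critical, with $c_+(\p)<\varrho$. Moreover $W^{(l)}(\p)\leq e^{\gamma l/3}W^{(l)}(\q)$ and $W^{(k,l)}(\p)\leq C\varrho^{k+l}$, with $C=C(\q,R)$.
\item[(b)] The $\p$-Boltzmann map, with patches sampled according to their weights at $g_c$, satisfies the two assumptions on sizes in Proposition \ref{prop:size}.
\item[(c)] In a $\p$-Boltzmann disk or cylinder with total boundary length $l$, the patches have total size $j$ with probability at most $Cl^5(j+1)^{-3/2}$.
\end{itemize}
\end{proposition}

A passage distance turns the patches into decorations satisfying (D2). The diameter $\Delta$ is at most twice the total length of the sides in the cluster along the boundary. So (D1) follows from part (a), \eqref{eq:rho} and Lemma \ref{lem:small}. All results of Section \ref{sec:dec} therefore apply to $\p$.

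\section{Scaling limit of the interacting map}\label{sec:main}

In this section $n$ counts sides instead of edges, and $\Pp$ refers to the decorated $\p$-Boltzmann map.

\begin{lemma}\label{lem:giant}
Let $\varepsilon$ be small enough. The total weight at $g_c$ of rooted configurations with $n$ sides is at least a negative power of $n$. In the random configuration, with probability tending to one, the clusters along any path of the tree have at most $\Lambda$ sides in total. Moreover
\[
\lim_{\epsilon\to0}\limsup_{n\to\infty}\ \mathrm{Prob}(\text{every core has fewer than }\epsilon n\text{ edges})=0.
\]
\end{lemma}
\begin{proof}
Let $\mu$ be the measure given by the weights at $g_c$ on configurations of any size $N$ with two distinguished sides. A core with a root and a marked vertex can be recorded by two sides. So Proposition \ref{prop:eff}(b) gives $\mu(N=n)\geq cn^{-3/2}$, and the first claim follows.

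Consider the chain of clusters on the path of the tree between the two sides, and let $D$ be their total number of sides. Given this chain, the rest consists of at most $D$ independent \emph{pieces}: a cylinder between each two consecutive clusters, and a disk in each other hole. Bound their weights by Proposition \ref{prop:eff}(a) and \eqref{eq:rho}. By Lemma \ref{lem:small}, the sum over an end cluster of the chain is then at most $C$. The sum over an inner cluster is at most $C\varepsilon$, since such a cluster has two holes and hence an active side. These bounds survive a factor $|\cl|e^{\theta|\cl|}$ for small $\theta>0$, which accounts for the choice of the next hole. Thus $\int e^{\theta D}\,\mathrm d\mu<\infty$. A union bound over pairs of sides gives the second claim.

If $N=n$ and $D\leq n/2$, the largest piece has size at least $n/(2D)$. Conditioning on the chain and on the other pieces, Proposition \ref{prop:eff}(c) gives
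\[
\mu(N=n,\text{ more than }K\text{ sides lie outside the largest piece})\leq Cn^{-3/2}\!\int\! D^8\,\mathbf 1_{\{N>K\}}\,\mathrm d\mu+Ce^{-cn}.
\]
The integral tends to zero as $K\to\infty$. So for two uniform sides of the random configuration, with probability close to one all but $K$ sides lie in one piece.

If this piece is a disk, both sides lie in one patch of size at most $K$. This has probability at most $K/n$, because such patches containing a given side are nested when $n>2K$. If the piece is a cylinder, the two sides lie in patches of size at most $K$ of a common core. When all cores have fewer than $\epsilon n$ edges, at most $\sum_{\text{cores}}(2KE)^2\leq2K^2\epsilon n^2$ pairs have this property. Let $n\to\infty$, then $\epsilon\to0$, and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A configuration rooted on a core is a decorated $\p$-Boltzmann map. By the first claim of Lemma \ref{lem:giant} and a union bound, with high probability all cores satisfy the conclusions of Lemma \ref{lem:apriori}, applied both with $n$ and with $n^{4/5}$. By the last claim, with probability close to one some core has $V\geq\epsilon n$, if $\epsilon$ is small.

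Sum the law of the configuration over all such cores, choosing in each a uniform vertex $v$ and a uniform root pointing away from $v$. The resulting measure has mass at most $1/\epsilon$. Its density with respect to $\Pp(\,\cdot\mid N=n)$ is proportional to
\[
\frac{n^2}{VE^+}\,\mathbf 1_{\{V\geq\epsilon n\}}.
\]
This quantity is bounded, since $E^+\geq V-1$. For small $\epsilon$ it converges in probability to a positive constant, by Proposition \ref{prop:size}(a). That statement also says that all patches have size at most $n^{4/5}$, so two cores with $V\geq\epsilon n$ occur with vanishing probability. Letting $\epsilon\to0$, the largest core with its patches has law $\Pp(\,\cdot\mid N=n)$, up to rooting and an error $o(1)$ in total variation.

Every other core lies in one of these patches. So it has at most $n^{4/5}$ vertices, and $\delta$-diameter $O(n^{0.21})$. With high probability all edge lengths are at most $\Lambda$. Following the tree from any side to the largest core, we meet at most $\Lambda$ cores, and clusters with at most $\Lambda$ sides in total. Hence every side is within distance $O(\Lambda n^{0.21})=o(n^{1/4})$ of the ports of the face of the largest core whose patch contains it.

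Proposition \ref{prop:size}(b) and (c) now give the GHP convergence. They also give the last statement of the theorem, because all passage distances are compared with the graph distance on the same core.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Regular maps}
Take $\beta=0$ and the dual graph distance. Theorem \ref{thm:main} says that maps with regular critical weights on their vertex degrees converge to the Brownian sphere. In particular, for every $p\geq3$ this holds for the uniform rooted $p$-regular planar map with the uniform measure on its vertices. The case $p=3$ is due to Curien and Le Gall \cite{CLG}.

\subsection{Weights on both vertices and faces}
Give each vertex of degree $k$ an additional weight $a_k$, as in the dually weighted maps of \cite{KSW}. Sharing $\log a_k$ among the $k$ sides that leave the vertex gives an interaction of range zero. So Theorem \ref{thm:main} applies whenever $|\log a_k|\leq\beta_0k$ for all $k$. For triangulations this includes the squared curvature action $\alpha\sum_v(\deg v-6)^2/\deg v$ with $25|\alpha|\leq\beta_0$.

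\subsection{Spin systems at high temperature}
A bounded nearest-neighbour interaction between spins on vertices or faces has range at most one. So maps coupled to the Ising, Potts, XY or $O(N)$ spin model converge to the Brownian sphere at high enough temperature, for either sign of the coupling and in a weak external field. The threshold $\beta_0$ does not depend on the spin space.

\appendix
\section{Proofs using mobiles}\label{sec:app}

\subsection{Mobiles as Galton--Watson trees}\label{sec:mobiles}
The bijection of \cite{BDG} encodes a map of law $\Pp$ by a \emph{mobile}. This is a plane tree with a labelled vertex for each vertex other than $v$, an unlabelled vertex for each face, and a flag for each edge whose ends are equidistant from $v$. We include the one-vertex mobile in $\Pp$, and in this appendix we do not count $v$ in $V$. The labels $\ell$ are the distances to $v$ up to a shift. The map is recovered by joining each corner to its successor along the contour. For labelled corners $i,j$ this gives
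\begin{equation}\label{eq:cactus}
d(i,j)\leq\ell(i)+\ell(j)-2\min_{[i,j]}\ell+2.
\end{equation}
Under $\Pp(\,\cdot\mid V=m)$ the contour and label functions, divided by $m^{1/2}$ and $m^{1/4}$, converge in distribution for the uniform topology to multiples of the Brownian excursion and the head of the Brownian snake \cite{Mar,ABA}.

Let $u=(x,y)$ be the generating functions of mobiles and half-mobiles, and put $P=z+y+x/z$. By \cite{Mie06} and \cite[Appendix A]{Bud}, we have $W_\bullet^{(l)}=[z^0]P^l$, $c_+=y+2\sqrt x$, and
\begin{equation}\label{eq:Phi}
u=\Phi(u,\q):=\Big(1+\sum_kq_k[z^{-1}]P^{k-1},\ \sum_kq_k[z^0]P^{k-1}\Big).
\end{equation}
The matrix $\partial_u\Phi$ has eigenvalues $\chi_\pm=(\partial_y\pm\sqrt x\,\partial_x)\Phi_2$. The sequence $\q$ is admissible exactly when \eqref{eq:Phi} has a positive solution with $\chi_+\leq1$. This solution is unique, and $\q$ is critical exactly when $\chi_+=1$. In the bipartite case we set $y=0$ and drop the second equation throughout.

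The \emph{blob} of a labelled vertex consists of its descendants down to the next labelled vertices, with their label increments and decorations. Under $\Pp$ the blobs are i.i.d.\ and form a critical Galton--Watson tree. Their generating function is found by solving the second equation of \eqref{eq:Phi} for $y$. It is analytic in $x$ and $\q$, because $\partial_y\Phi_2<1$ in the non-bipartite case. Hence the total face degree of a blob has an exponential moment. Under the assumptions of Proposition \ref{prop:size}, its total size has a moment of order $5/4$.

The first estimate in \eqref{eq:vol} is now the classical one for the total progeny. The second follows because $[z^0]P^l$ describes a collection of at most $l$ independent mobiles and half-mobiles.

Given $V=m$, the blobs $b_1,\ldots,b_m$ in depth-first order are a cyclic shift of i.i.d.\ blobs conditioned to have $m-1$ children in total. By the local limit theorem, each half of that conditioned sequence has bounded density with respect to the i.i.d.\ law. So for every integrable $\varphi$,
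\begin{equation}\label{eq:lln}
\max_{j\leq m}\Big|\sum_{i\leq j}\varphi(b_i)-j\,\E\varphi\Big|=o(m)\qquad\text{in probability.}
\end{equation}

We can now prove the last bound of Lemma \ref{lem:apriori}. It suffices to work under $\Pp$, since pointing changes probabilities by a polynomial factor. Given $V=m\leq n$, the tree of blobs has height at least $n^{0.51}$ with probability at most $Ce^{-cn^{0.02}}$ \cite{ADJ}. By the many-to-one formula, the expected number of vertices in generation $j$ with a given label is the law at time $j$ of a random walk whose steps have an exponential moment. Let $a$ be the mean step. Up to a probability $Ce^{-n^c}$, all labels in each generation $j\leq n^{0.51}$ are within $n^{0.258}$ of $aj$. The convergence of the contour and label functions forces $a=0$, and the bound follows.

\subsection{Proof of Proposition \ref{prop:size}}\label{sec:proofsize}
We compare two conditionings after removing a small part of the map, an idea used for quadrangulations with a boundary in \cite{BCFS}.

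\begin{proof}
Let $\bar s$ be the mean size of a blob. By Theorem \ref{thm:dec} and \eqref{eq:vol} we can choose $m=m(n)\sim n/\bar s$ such that (b) holds under $\Pp(\,\cdot\mid V=m)$. Under this law (a) follows from \eqref{eq:lln}. So does (c): the measure defined by the sizes and the uniform measure can be coupled so that depth-first indices differ by $o(m)$, and then \eqref{eq:cactus} applies. It remains to transfer these statements to the law given $N=n$.

Fix $\epsilon>0$. Choose a blob, uniformly if we condition on $V=m$, and proportionally to its size if we condition on $N=n$. Let $o$ be the first labelled vertex on the path from the root to this blob that has at least $(1-\epsilon)m$ labelled vertices outside its subtree $\mathcal T_o$. Let $\mathcal R$ be the decorated mobile with $\mathcal T_o$ removed and $o$ marked. The property defining $o$ can be read off from $\mathcal R$. Put $m'=m-V(\mathcal R)$ and $n'=n-N(\mathcal R)$, where $V(\mathcal R)$ does not count $o$. By the branching property, the two laws of $\mathcal R$ have densities
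\[
\frac{m'\,\Pp(V=m')}{m\,\Pp(V=m)}\qquad\text{and}\qquad\frac{n'\,\Pp(N=n')}{n\,\Pp(N=n)}
\]
with respect to a common measure. Under the first law, convergence of the contour shows that $o$ exists with high probability and that $m'/m$ is bounded away from zero in probability. Also $n'=\bar sm'+o(m)$ by \eqref{eq:lln}. So the ratio of the densities tends to one in probability. The two mobiles can therefore be coupled so that, with high probability, they differ only in $\mathcal T_o$, which has size at most $2\epsilon n$ in both. As $\epsilon$ is arbitrary, the limits in (a) follow.

Given $N=n$, make a second independent choice, yielding $o'$ and $\mathcal R'$. With probability at least $1-2\epsilon-o(1)$ the second blob is outside $\mathcal T_o$. Then $\mathcal T_o$ and $\mathcal T_{o'}$ are disjoint, so $\mathcal T_o$ is contained in $\mathcal R'$. Applying the coupling to $\mathcal R'$ identifies $\mathcal T_o$ with a subtree of size at most $2\epsilon n$ in a mobile conditioned on $V=m$. This gives the bound on $\max s_f$. By tightness of the label function it also gives $\eta(\epsilon)$, tending to zero with $\epsilon$, with the following property. With probability at least $1-\eta(\epsilon)-o(1)$, the labels in both versions of $\mathcal T_o$ are within $H=\eta(\epsilon)n^{1/4}$ of $\ell(o)$.

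On this event, take the maximal cyclic contour interval around $\mathcal T_o$ on which the labels are at least $\ell(o)-H-2$. A successor relation that is not common to both mobiles involves a corner of $\mathcal T_o$ in one of them. So its ends lie in this interval and have labels at most $\ell(o)+H+2$, where we count $v$ as part of the interval if the interval is the whole contour. By \eqref{eq:cactus} all such points are within distance $C(H+1)$ of $o$ in both maps. Thus the two decorated maps agree except for faces within distance $C(H+\Lambda)$ of $o$.

Lemma \ref{lem:apriori} applies under both conditionings. Keeping the parts of a geodesic before its first and after its last visit to these faces, we see that $d$ and $\delta$ differ between the two maps by at most $C(H+\Lambda)$. The masses agree outside $\mathcal T_o$. Letting $n\to\infty$ and then $\epsilon\to0$ gives (b) and (c).
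\end{proof}

\subsection{Proof of Proposition \ref{prop:eff}}\label{sec:proofeff}
\begin{proof}
We use the classical formula for cylinders \cite[Section 3.2]{Eyn},
\begin{equation}\label{eq:cyl}
W^{(k,l)}=\sum_{j\geq1}j\,[z^j]P^k\,[z^{-j}]P^l.
\end{equation}
Like $W_\bullet^{(l)}$, this is a polynomial in $u$ with non-negative coefficients. Marking an edge amounts to inserting a marked digon. So Euler's formula gives $W^{(l)}(\p)=\hat W^{(l)}(u(\p),\p)$ for any weights $\p$, where
\[
\hat W^{(l)}(u,\p)=W_\bullet^{(l)}(u)-\tfrac12W^{(2,l)}(u)+\sum_k\frac{p_k}kW^{(k,l)}(u).
\]
The total derivative of $W^{(l)}$ in $p_k$ is $W^{(k,l)}/k$, which is already the partial derivative of $\hat W^{(l)}$. Hence $\partial_u\hat W^{(l)}\cdot\partial_{p_k}u=0$ as formal series. At $\p=0$ the vectors $\partial_{p_2}u$ and $\partial_{p_1}u$ form the standard basis. Therefore
\begin{equation}\label{eq:stat}
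\partial_u\hat W^{(l)}(u(\p),\p)=0.
\end{equation}

\emph{Definition of $g_c$.} Use the norm $\|\p\|=\sum_k|p_k|\varrho^k$. Write $u(g)=u(\p(g))$ and $u^0(g)=u(\q_g)$. Consider the complex $\eta$-neighbourhood of the compact set $\{(g,u^0(g),\q_g):|g|\leq1\}$. For small $\eta$, the quantity $|y|+2|x|^{1/2}$ stays below a number smaller than $\varrho$ there. So $\Phi$ and $\hat W^{(l)}$ are analytic, $|W^{(k,l)}|\leq C\varrho^{k+l}$, and $\hat W^{(l)}$ is Lipschitz with constant $C\varrho^l$. After decreasing $\eta$ we have $|g|\leq e^{\gamma/3}$, and $|\hat W^{(l)}|\leq e^{\gamma l/3}W^{(l)}(\q)$ for all $l\geq1$. By Lemma \ref{lem:small} and \eqref{eq:rho}, the map $\Psi(g,\hat W(u,\p))$ is then analytic with norm $O(\varepsilon)$. By Cauchy's estimate its derivative is $O(\varepsilon)$ within distance $\eta/2$ of the compact set.

For $g\geq0$ let $S(g)=|u(g)-u^0(g)|_1+\|\p(g)-\q_g\|$. This is a power series with non-negative coefficients and $S(0)=0$. Let $g_c$ be the largest $g\in[0,1]$ with $S(g)\leq\eta/2$. The bounds above hold at $(g,u(g),\p(g))$ for all complex $|g|\leq g_c$. This gives the inequalities in (a), and \eqref{eq:fixed} gives $\|\p(g_c)-\q_{g_c}\|=O(\varepsilon)$.

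Along any sequence of interactions with $\varepsilon\to0$, a limit point $(g,u)$ of $(g_c,u(g_c))$ solves $u=\Phi(u,\q_g)$ with $\chi_+\leq1$. So $u=u^0(g)$. Hence $S(g_c)<\eta/4$ for small $\varepsilon$, uniformly in the interaction.

\emph{Criticality.} Near each $(g,u(g))$ with $|g|\leq g_c$, the implicit function theorem solves $\p=\q_g+\Psi(g,\hat W(u,\p))$ analytically as $\p=Q(g,u)$. By \eqref{eq:stat}, $\partial_uQ(g,u(g))=0$. So the equation
\begin{equation}\label{eq:red}
u=\Phi(u,Q(g,u))
\end{equation}
has Jacobian $\partial_u\Phi$ along our solution. Suppose $\chi_+<1$ at $g_c$. Then $g_c<1$, because $\q$ is critical and $\chi_+$ is increasing. The solution extends analytically past $g_c$. By Pringsheim's theorem (or, if $g_c=0$, by uniqueness of the formal solution) $S$ converges beyond $g_c$. This contradicts $S(g_c)<\eta/4$ and the definition of $g_c$. So $\chi_+=1$, and $\p(g_c)$ is critical. It is regular because $c_+(\p)<\varrho$.

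\emph{The singularity.} At $g_c$ the eigenvalue $1$ of $\partial_u\Phi$ is simple, with positive left and right eigenvectors $a$ and $b$. The vector $\xi=\partial_\p\Phi\,\partial_gQ$ is non-negative and non-zero, since $\partial_gQ=\p'(g_c)$. So $a\cdot\xi>0$, and the nearby solutions of \eqref{eq:red} form an analytic curve $(g(\sigma),u(\sigma))$ with $\dot g(0)=0$ and $\dot u(0)=b$. On this curve $\partial_uQ=0$, by analytic continuation. Differentiating \eqref{eq:red} twice and pairing with $a$ gives
\[
(a\cdot\xi)\,\ddot g(0)=-a\cdot\partial_u^2\Phi[b,b]<0.
\]
Thus $u$ is an analytic function of $\sqrt{g_c-g}$ with non-zero linear term.

Let $\mathsf d$ be the greatest common divisor of the exponents in $x(g)$. If $|g|=g_c$ and $g^{\mathsf d}\neq g_c^{\mathsf d}$, then $|x(g)|<x(g_c)$ because $x(0)=1$. So $|\chi_\pm|<1$, and $u$ extends analytically at $g$. Singularity analysis \cite[Chapter VI]{FS} now gives
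\[
\Pp(N=n)=\frac{g_c^n\,[g^n]x(g)}{x(g_c)}\sim cn^{-3/2}\qquad\text{along the multiples of }\mathsf d.
\]
Also $\p'(g)=\partial_gQ(g,u(g))$, so $\|\p'(g_c)-\p'(g)\|\leq C\sqrt{g_c-g}$. Taking $g=g_c(1-1/j)$ gives $\sum_kp_k\varrho^k\,\E_k[s;s\geq j]\leq Cj^{-1/2}$, and hence the moment of order $5/4$. This proves (b).

If $y\neq0$, the first equation of \eqref{eq:Phi} shows that $x(g)$ dominates $cg^iy(g)$ coefficientwise for some $i$. So $g_c^n[g^n]y=O(n^{-3/2})$ as well. A sum of at most $l$ independent variables, each with point masses $O((j+1)^{-3/2})$, has point masses $O(l^{5/2}(j+1)^{-3/2})$. By \eqref{eq:cyl} this gives (c) for cylinders, and likewise for pointed disks. The series for unpointed disks is dominated coefficientwise by the pointed one, and $W_\bullet^{(l)}/W^{(l)}\leq Cl^2$ by \eqref{eq:facts}. This completes the proof of (c).
\end{proof}

\end{document}
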